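\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate,hyperref}

\def\eps{\varepsilon}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathcal{H}}
\newcommand{\de}{\partial}
\newcommand{\Sp}{\mathbb S^2_+}
\newcommand{\Eq}{\mathbb S^1}
\newcommand{\Hs}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dive}{div}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}

\title[Uniqueness of blow-up limits up to codimension four]{Uniqueness of blow-up limits up to codimension four for the lower dimensional obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

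\begin{document}

\begin{abstract}
We prove that solutions of the lower dimensional obstacle problem in $\R^3$ have a unique blow-up at every free boundary point, and that in $\R^d$ uniqueness can fail only on a set of Hausdorff dimension at most $d-4$. Both results hold for every $s\in(0,1)$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $s\in(0,1)$ and $d\ge3$, and set $a:=1-2s$. We write $x=(x',x_d)\in\R^{d-1}\times\R$ and $B_1':=B_1\cap\{x_d=0\}$. Let $\mathcal A$ be the set of functions in $H^1(B_1,|x_d|^a)$ that are even in $x_d$ and nonnegative on $B_1'$. A \emph{solution of the lower dimensional obstacle problem} is a function $u\in\mathcal A$ such that
\begin{equation}\label{pbm}
\int_{B_1}|x_d|^a|\nabla u|^2\,dx\le\int_{B_1}|x_d|^a|\nabla v|^2\,dx\quad\text{for all $v\in\mathcal A$ with $v=u$ on $\de B_1$.}
\end{equation}
Its \emph{free boundary} $\Gamma(u)$ is the boundary of $\{u=0\}\cap B_1'$ relative to $B_1'$. The \emph{blow-up limits} of $u$ at $x_0\in\Gamma(u)$ are the subsequential limits, as $r\to0$, of
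$$u_{x_0,r}(x):=\frac{u(x_0+rx)}{\|u(x_0+r\,\cdot)\|_{L^2(\de B_1,|x_d|^a)}}.$$
They are homogeneous solutions, all of the same degree, which is called the \emph{frequency} of $x_0$. The question is whether they can depend on the subsequence.
\smallskip

The blow-up is known to be unique at points of frequency $1+s$ \cite{acs,css}, at points of even frequency \cite{gape,garo} and, for $s=\frac12$, at points of odd frequency \cite{frs,sy1,cave}. For $d=3$ and $s=\frac12$, Savin and Yu \cite{sy2} treated the points at which some blow-up is a half-space solution of degree $\frac72$. With no restriction on the frequency, Colombo, Spolaor and Velichkov \cite{csv}, completing work of Focardi and Spadaro \cite{fosp}, showed that the blow-up is unique and two-dimensional at $\HH^{d-2}$-almost every free boundary point. For $s=\frac12$, Franceschini and Serra \cite{frse} reduced the exceptional set to dimension $d-3$, and obtained a higher order expansion outside it. All these results use an explicit description of the blow-ups, which is not available for general homogeneous solutions of three variables.

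We remove the exceptional set in dimension three, and we bound its dimension by $d-4$ in general. Let $\mathcal F_s\subset[0,\infty)$ be the set of degrees of the nonzero homogeneous solutions in $\R^3$.

\begin{teo}\label{t:main}
Let $s\in(0,1)$, $d\ge3$, and let $u$ be a solution of \eqref{pbm}. There is a set $\Sigma\subset\Gamma(u)$, empty if $d=3$ and of Hausdorff dimension at most $d-4$ if $d\ge4$, such that at every $x_0\in\Gamma(u)\setminus\Sigma$:
\begin{enumerate}[(i)]
\item the blow-up limit $u_{x_0}$ is unique, and the curve $r\mapsto u_{x_0,r}\in L^2(\de B_1,|x_d|^a)$ has finite length near $r=0$;
\item the frequency belongs to $\mathcal F_s$, a set with no finite accumulation point;
\item $u_{x_0}(x)=\bar u(x'\cdot e_1,x'\cdot e_2,x_d)$, where $e_1,e_2\in\R^{d-1}$ are orthonormal and $\bar u$ is a homogeneous solution in $\R^3$.
\end{enumerate}
Moreover, the points of $\Gamma(u)\setminus\Sigma$ at which $u_{x_0}$ is not of the form $\bar u(x'\cdot e,x_d)$ are covered by countably many $(d-3)$-dimensional Lipschitz graphs (countably many points, if $d=3$).
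\end{teo}

\begin{oss}[The method]
The main new ingredient is a \L ojasiewicz inequality for the obstacle problem on the two-dimensional sphere, valid with no assumption on the contact set (Proposition \ref{p:loj}). We show that, after a finite dimensional reduction, the contact set has a bounded number of arcs, and that the energy is an o-minimal function of their endpoints, even when these collide. We can then apply a theorem of Kurdyka \cite{kur}.

The use of \L ojasiewicz inequalities for uniqueness, also on the cross-section of a cylindrical cone, is due to Simon \cite{si83,si95}. Constrained versions for obstacle problems appear in \cite{csv2}. Our dichotomy between decay and flatness, and the counting of scales that follows it, are modelled on \cite{frse,frs2}. The control of derivatives by the pinching of the frequency goes back to \cite{dmsv,fosp}. For other linear boundary value problems, o-minimality was studied in \cite{kai}, and analytic dependence on small holes in \cite{damu}.
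\end{oss}

\begin{oss}[What is sharp and what remains open]\label{r:sharp}
The bound $d-4$ is optimal for (iii), as shown by $x_1^2+x_2^2+x_3^2-\frac{3}{1+a}x_d^2$. In (ii), the set $\mathcal F_s$ cannot be replaced by the list $2m$, $2m-1+s$, $2m+2s$ of two-dimensional frequencies. For $s=\frac12$ this follows from the examples of Franceschini and Savin \cite{frsa}, and Appendix \ref{a} gives an argument for every $s$.

We do not prove uniqueness at every point when $d\ge4$. If uniqueness failed at one point in $\R^4$, then adding dummy variables would make it fail on a $(d-4)$-plane in $\R^d$. Any better dimension bound in (i) therefore requires the full result in $\R^4$.
\end{oss}

\section{Main lemma and proof of Theorem \ref{t:main}}

In this section all integrals on subsets of $\R^d$, and all $L^2$ and $H^1$ norms, carry the weight $|x_d|^a$. For a solution $u\not\equiv0$ and $x_0\in B_1'$, set
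$$H(x_0,r):=\int_{\de B_r(x_0)}u^2,\qquad N(u,x_0,r):=\frac{r}{H(x_0,r)}\int_{B_r(x_0)}|\nabla u|^2.$$
We use the following known facts (see \cite{css} and \cite[Section 2]{fosp}).

\noindent$\bullet$ {\bf Regularity.} The function $u$ is continuous. The measure $-\dive(|x_d|^a\nabla u)$ is concentrated on $B_1'$, where it has a continuous nonnegative density that vanishes on $\{u>0\}$.

\noindent$\bullet$ {\bf Monotonicity.} We have $\int_{B_r(x_0)}|\nabla u|^2=\int_{\de B_r(x_0)}u\,\de_\nu u$, $\ r\de_r\log H=d-1+a+2N$, and
\begin{equation}\label{e:mono}
r\de_rN=\frac2H\int_{\de B_r(x_0)}\big((x-x_0)\cdot\nabla u-Nu\big)^2=2\,\|r\de_ru_{x_0,r}\|_{L^2(\de B_1)}^2.
\end{equation}
We write $N(u,x_0,0)$ for the limit as $r\to0$, and $\mathcal S_\lambda:=\{x\in\Gamma(u):N(u,x,0)=\lambda\}$.

\noindent$\bullet$ {\bf Compactness.} If $x_0\in\mathcal S_\lambda$ and $r_n\to0$, a subsequence of $u_{x_0,r_n}$ converges locally uniformly and strongly in $H^1_{\rm loc}$ to a nonzero $\lambda$-homogeneous solution.
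\smallskip

Let $\Sp$ be the upper unit hemisphere of $\R^3$, with longitude $\phi$, height $y$ and equator $\Eq=\{y=0\}$. Integrals on $\Sp$ carry the weight $y^a$. We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the product and norm of $L^2(\Sp)$, and we set
$$\Hs:=H^1(\Sp),\qquad\|v\|_\Hs^2:=\|\nabla v\|^2+\|v\|^2,\qquad K:=\{v\in\Hs:v\ge0\text{ on }\Eq\}.$$
Given $\lambda\ge0$, let
$$\Lambda:=\lambda(\lambda+1+a),\qquad Q(v,\varphi):=\int_{\Sp}\big(\nabla v\cdot\nabla\varphi-\Lambda v\varphi\big),\qquad Q(v):=Q(v,v).$$
We consider pairs $v\in K$, $f\in L^2(\Sp)$ such that
\begin{equation}\label{e:vi}
Q(v,\varphi-v)\ge\langle f,\varphi-v\rangle\quad\text{for every }\varphi\in K.
\end{equation}
If $U$ is the even $\lambda$-homogeneous extension of $v$ and $\Phi$ is an even test function, then
\begin{equation}\label{e:ext}
\int_{\R^3}\nabla U\cdot\nabla\Phi=2\int_0^\infty\rho^{\lambda+a}\,Q\big(v,\Phi(\rho\,\cdot)\big)\,d\rho.
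\end{equation}
Thus $U$ is a solution exactly when \eqref{e:vi} holds with $f=0$.

We call $\psi:(0,t_0]\to(0,\infty)$ a \emph{gauge} if $\psi(t)/t$ is nondecreasing and at most $1$, and $\int_0^{t_0}\psi^{-1/2}<\infty$. Since $t\,\psi(t)^{-1/2}\le\int_0^t\psi^{-1/2}$, every gauge satisfies
\begin{equation}\label{e:gauge}
t^2/\psi(t)\to0\quad\text{as }t\to0.
\end{equation}
The next result is proved in Sections \ref{s:loj} and \ref{s:def}.

\begin{prop}[\L ojasiewicz inequality]\label{p:loj}
For every $\lambda\ge0$ there is a gauge $\psi_0:(0,t_0]\to(0,\infty)$ such that every pair $(v,f)$ as in \eqref{e:vi} satisfies
\begin{equation}\label{e:loj}
|Q(v)|\le t\,\|v\|^2+\frac{t}{\psi_0(t)}\,\|f\|^2\quad\text{for every }t\in(0,t_0].
\end{equation}
\end{prop}

It implies that the points at which the frequency decreases slowly lie near a $(d-4)$-plane.

\begin{lemma}[Pinching lemma]\label{l:main}
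For every $\lambda\ge0$ there are a gauge $\psi:(0,w_0]\to(0,\infty)$ and constants $c_\eps\in(0,\frac12]$, for $\eps\in(0,1)$, with the following property. Let $u\not\equiv0$ be a solution, let $w\in(0,w_0]$, and let $F\subset B_1'$ have diameter at most $r$. Suppose that every $x\in F$ satisfies $B_{6r}(x)\subset B_1$ and
$$\lambda+w-c_\eps\psi(w)\le N(u,x,r)\le N(u,x,5r)\le\lambda+w.$$
If $d=3$, then $F$ is empty. If $d\ge4$, then $F$ lies in the $\eps r$-neighborhood of an affine $(d-4)$-plane.
\end{lemma}

\begin{proof}
We will choose $w_0\le1$, so that $\delta:=c_\eps\psi(w)\le w/2\le1/2$. Only these bounds are used before the last paragraph. The constants $C$ depend on $d,s,\lambda$, and the constants $C_\eps$ also on $\eps$.

If the conclusion fails, there are $x_0,\dots,x_{d-3}\in F$, each at distance at least $\eps r$ from the affine span of the previous ones. After rescaling, $x_0=0$, $r=1$ and $H(0,1)=1$. After a rotation of $\R^{d-1}$, we can write $x=(z,\bar x)\in\R^{d-3}\times\R^3$, where the $z$-space is spanned by $x_1,\dots,x_{d-3}$. Set $\rho:=|\bar x|$ and $Z:=\rho\,\de_\rho u-\lambda u$.
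\smallskip

\noindent\emph{Step 1: almost invariance.} We claim that
\begin{equation}\label{e:D}
\mathcal D:=\|\nabla_zu\|_{H^1(B_1)}^2+\|Z\|_{H^1(B_1)}^2\le C_\eps\delta+Cw^2.
\end{equation}
Since $H$ increases with the radius and $N(u,0,5)\le\lambda+1$, we have $H(x_i,3)\le\int_{B_5}u^2\le C$ and $\|u\|_{H^1(B_1)}\le C$. Let $Z_i:=(x-x_i)\cdot\nabla u-(\lambda+w)u$. By \eqref{e:mono}, writing $N=N(u,x_i,t)$,
$$\int_{B_3(x_i)\setminus B_2(x_i)}Z_i^2=\int_2^3H(x_i,t)\Big(\frac t2\,\de_tN+(N-\lambda-w)^2\Big)dt\le C\delta.$$
If $g=u_1-u_2$ is a difference of two solutions and $0\le\eta\le1$ is an even cutoff, then $u_1-\eta^2g$ and $u_2+\eta^2g$ are admissible. Adding the two variational inequalities gives $\int\nabla g\cdot\nabla(\eta^2g)\le0$, that is,
\begin{equation}\label{e:cacc}
\int|\nabla(\eta g)|^2\le\int|\nabla\eta|^2g^2.
\end{equation}
Take $u_1=e^{-(\lambda+w)h}u(x_i+e^h(\cdot-x_i))$, $u_2=u$, and $\eta\in C_c^\infty(B_3(x_i))$ equal to $1$ on $B_2(x_i)\supset B_1$. Dividing by $h^2$, letting $h\to0$ and using the Poincar\'e inequality, we get $\|Z_i\|_{H^1(B_1)}^2\le C\delta$. Now \eqref{e:D} follows from $x_i\cdot\nabla u=Z_0-Z_i$ and $Z=Z_0+wu-z\cdot\nabla_zu$.
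\smallskip

\noindent\emph{Step 2: slicing.} The field $|x_d|^a(0,\bar x)/\rho^2$ has divergence $(1+a)|x_d|^a/\rho^2$. Hence, for smooth $g$,
\begin{equation}\label{e:div}
\int_{\de B_1}g^2=\int_{B_1}\Big((1+a)\frac{g^2}{\rho^2}+\frac{2g\,\de_\rho g}{\rho}\Big).
\end{equation}
As $1+a>0$, this and the trace inequality give the Hardy inequality $\int_{B_1}g^2/\rho^2\le C\|g\|_{H^1(B_1)}^2$. Both extend to $H^1(B_1)$ by density.

For $|z|^2+\rho^2<1$, let $v_{z,\rho}(\theta):=u(z,\rho\theta)$, $\theta\in\Sp$. Define $f_{z,\rho}$ in the same way from
$$f:=\rho^2\Delta_zu+\rho\,\de_\rho Z+(\lambda+1+a)Z.$$
With $d\nu:=2\rho^a\,d\rho\,dz$, the Hardy inequality gives
\begin{equation}\label{e:slices}
\int\|v_{z,\rho}\|^2d\nu=\int_{B_1}\frac{u^2}{\rho^2}\le C,\qquad\int\|f_{z,\rho}\|^2d\nu=\int_{B_1}\frac{f^2}{\rho^2}\le C\mathcal D.
\end{equation}
By Step 1 we may integrate by parts in $z$ and $\rho$. For every even $\Phi\in H^1$ with compact support in $B_1\cap\{\rho>0\}$, this gives
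$$\int_{B_1}\nabla u\cdot\nabla\Phi=\int\big(Q(v_{z,\rho},\Phi_{z,\rho})-\langle f_{z,\rho},\Phi_{z,\rho}\rangle\big)\,d\nu.$$
Let $\chi(z,\rho)\ge0$ be a test function. The left side vanishes for $\Phi=\chi u$, and it is nonnegative for $\Phi=\chi\varphi(\theta)$ with $\varphi\in K$. Letting $\varphi$ run over a countable dense subset of $K$, we see that $(v_{z,\rho},f_{z,\rho})$ satisfies \eqref{e:vi} for almost every $(z,\rho)$.
\smallskip

\noindent\emph{Step 3: conclusion.} By \eqref{e:div} with $g=u$,
$$N(u,0,1)-\lambda=\int_{B_1}|\nabla u|^2-\lambda\int_{\de B_1}u^2=\int_{B_1}\Big(|\nabla_zu|^2+\frac{Z^2}{\rho^2}\Big)+\int Q(v_{z,\rho})\,d\nu.$$
The left side is at least $w/2$. By \eqref{e:loj}, \eqref{e:slices} and $t/\psi_0(t)\ge1$, there is $C_0=C_0(d,s,\lambda)\ge1$ such that
$$\frac w2\le C_0t+C_0\frac{t}{\psi_0(t)}\,\mathcal D\quad\text{for every }t\in(0,t_0].$$
Define the gauge $\psi(w):=\psi_0(w/(4C_0))$. For $t=w/(4C_0)$ we obtain
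$$\psi(w)\le\mathcal D\le C_\eps c_\eps\psi(w)+Cw^2.$$
By \eqref{e:gauge}, we can choose $w_0\le\min\{1,t_0\}$, independent of $\eps$, so that $Cw^2\le\psi(w)/2$ on $(0,w_0]$. Choosing $c_\eps<1/(2C_\eps)$ gives a contradiction.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:main}]
\emph{Step 1: counting scales.} Fix $\lambda\ge0$, and let $\psi$ and $w_0=w_0(\lambda)$ be as in Lemma \ref{l:main}. Let $\Sigma_\lambda$ be the set of $x\in\Gamma(u)$ with $N(u,x,0)\in[\lambda,\lambda+w_0)$ such that either $N(u,x,0)\ne\lambda$, or the curve in (i) has infinite length. We claim that $\Sigma_\lambda$ is empty if $d=3$ and has dimension at most $d-4$ otherwise.

The set $\Sigma_\lambda$ is a countable union of sets $E$ of the following kind: $E$ lies in a half-open cube of $\R^{d-1}$ of diameter $r_0$, and all $x\in E$ satisfy $B_{6r_0}(x)\subset B_1$ and $N(u,x,5r_0)\le\lambda+w_0$. Fix such an $E$ and an integer $L\ge5$, and set
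$$c:=c_{1/L},\qquad r_k:=L^{-k}r_0,\qquad w_{j+1}:=w_j-c\,\psi(w_j).$$
The numbers $b_j:=(w_j-w_{j+1})^{1/2}$ are nonincreasing, and
$$\sum_jb_j=\sum_j\frac{w_j-w_{j+1}}{\sqrt{c\,\psi(w_j)}}\le\int_0^{w_0}(c\,\psi)^{-1/2}<\infty.$$
In particular $w_j\to0$ and $w_{2^i}\le\sum_{l\ge i}2^lb_{2^l}^2$. Hence
\begin{equation}\label{e:sum}
\sum_i\big(2^iw_{2^i}\big)^{1/2}\le\sum_i\sum_{l\ge i}2^{(i+l)/2}b_{2^l}\le C\sum_l2^lb_{2^l}<\infty.
\end{equation}

Subdivide the initial cube repeatedly into $L^{d-1}$ equal cubes, so that the cubes of generation $k$ have diameter $r_k$. To each cube $R$ of generation $k$ we assign a label $j$ such that
\begin{equation}\label{e:label}
N(u,x,5r_k)\le\lambda+w_j\quad\text{for every }x\in E\cap R.
\end{equation}
The initial cube has label $0$. If $R$ has label $j$, let
$$F:=\{x\in E\cap R:N(u,x,r_k)\ge\lambda+w_{j+1}\}.$$
The children of $R$ that meet $F$ get the label $j$, and the others get $j+1$. Since $5r_{k+1}\le r_k$, this preserves \eqref{e:label}. By Lemma \ref{l:main}, at most $C_dL^{d-4}$ children keep the label $j$, and none does if $d=3$.

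Let $x\in E$, and suppose that for all large $k$ the cube of generation $k$ containing $x$ has label at least $k/L$. With $\varrho_i:=r_{L2^i}$, we then have $N(u,x,\varrho_i)\le\lambda+w_{2^i}$ for large $i$. So $N(u,x,0)=\lambda$ and, by \eqref{e:mono} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:length}
\int_{\varrho_{i+1}}^{\varrho_i}\|\de_ru_{x,r}\|_{L^2(\de B_1)}\,dr\le\Big(\frac{w_{2^i}}2\log\frac{\varrho_i}{\varrho_{i+1}}\Big)^{1/2}\le C_L\big(2^iw_{2^i}\big)^{1/2}.
\end{equation}
By \eqref{e:sum} the length is finite, which contradicts $x\in\Sigma_\lambda$.

Thus every $x\in E$ lies, for infinitely many $k$, in a cube of generation $k$ with label less than $k/L$. If $d=3$ there are no such cubes, so $E=\emptyset$. If $d\ge4$, there are at most $2^k$ ways to choose the generations at which the label increases, so the number of such cubes is at most $(2C_d)^kL^{(d-4)k+3k/L}$. Therefore
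$$\dim_\HH E\le d-4+\frac3L+\frac{\log(2C_d)}{\log L},$$
and the claim follows as $L\to\infty$.
\smallskip

\noindent\emph{Step 2: proof of} (i). Countably many intervals $[\lambda_i,\lambda_i+w_0(\lambda_i))$ cover $[0,\infty)$. Indeed, countably many of the open intervals $(\lambda,\lambda+w_0(\lambda))$ cover their union, and the $\lambda$ outside this union have pairwise disjoint intervals. Let $\Sigma':=\bigcup_i\Sigma_{\lambda_i}$. At $x_0\in\Gamma(u)\setminus\Sigma'$ the frequency is one of the $\lambda_i$ and the length is finite. So $u_{x_0,r}$ converges in $L^2(\de B_1)$, and by homogeneity all the blow-ups at $x_0$ coincide.
\smallskip

\noindent\emph{Step 3: proof of} (iii) \emph{and of the last assertion.} We use a splitting argument as in \cite{csv}. For $x_0\in\mathcal S_\lambda\setminus\Sigma'$, let $T_{x_0}:=\{e\in\R^{d-1}\times\{0\}:\de_eu_{x_0}=0\}$. Suppose that $x_n\in\mathcal S_\lambda$, $0<t_n:=|x_n-x_0|\to0$ and $(x_n-x_0)/t_n\to e$. For every $R>0$ and every small $\sigma>0$,
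$$\lambda\le\lim_nN(u,x_n,Rt_n)=N(u_{x_0},e,R)\le\lim_nN(u,x_n,\sigma)=N(u,x_0,\sigma).$$
Letting $\sigma\to0$ gives $N(u_{x_0},e,\cdot)\equiv\lambda$. By \eqref{e:mono}, $u_{x_0}$ is $\lambda$-homogeneous about $e$ as well as about $0$. Subtracting the two Euler identities, we find $e\in T_{x_0}$.

It follows that $\{x_0\in\mathcal S_\lambda\setminus\Sigma':\dim T_{x_0}=k\}$ is a countable union of sets on each of which $\dist(x-\tilde x,T)\le\frac12|x-\tilde x|$ for all pairs of points $x,\tilde x$ and a fixed $k$-plane $T$. Each such set lies in a Lipschitz graph over $T$. Only countably many $\lambda$ occur, so we may take $\Sigma$ to be the union of $\Sigma'$ and the points with $\dim T_{x_0}\le d-4$. This proves (iii), and the case $k=d-3$ gives the last assertion.
\smallskip

\noindent\emph{Step 4: proof of} (ii). By (iii), the frequency is in $\mathcal F_s$. Fix $\lambda\ge0$, and let $v$, with $\|v\|=1$, be the restriction to $\Sp$ of a homogeneous solution of degree $\lambda'\ne\lambda$. Then \eqref{e:vi} holds with $f=(\Lambda'-\Lambda)v$, where $\Lambda'=\lambda'(\lambda'+1+a)$, and $Q(v)=\Lambda'-\Lambda$. If $t:=|\Lambda'-\Lambda|/2\le t_0$, then \eqref{e:loj} gives $\psi_0(t)\le4t^2$. By \eqref{e:gauge}, $\lambda'$ cannot be arbitrarily close to $\lambda$.
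\end{proof}

\section{Proof of Proposition \ref{p:loj}}\label{s:loj}

From now on $s$ and $\lambda$ are fixed, and constants may depend on them. \emph{Definable} means definable in the structure $\R_{\rm an,exp}$, which is o-minimal \cite{vdm1}; see \cite{vdm2} for background. Polynomials, $\exp$, $\log$ and restrictions of real analytic functions to compact cubes are definable. Definability is preserved by finite unions, compositions, derivatives, and infima over some of the variables. A definable function on $(0,t_0)$ is monotone near $0$.

\begin{teo}[Kurdyka; Theorem 1 of \cite{kur}]\label{t:kur}
Let $F$ be a positive differentiable function on a bounded open subset of $\R^n$, definable in an o-minimal structure. There are $c,t_0>0$ and a positive, strictly increasing $C^1$ function $\Psi$ on $(0,\infty)$, definable in the same structure, such that $|\nabla(\Psi\circ F)|\ge c$ on $\{F<t_0\}$.
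\end{teo}

The function $\psi:=(c/\Psi')^2$ satisfies $\int_0\psi^{-1/2}<\infty$, and $\psi(t)/t$ is monotone near $0$. So either $\psi$ is a gauge on a small interval, or it dominates a gauge $c't$ there. The minimum of finitely many gauges is a gauge. Applying the theorem to $\pm F$ on $\{\pm F>0\}$, we conclude that for finitely many differentiable definable functions $F$ on bounded open sets there is one gauge $\psi_1:(0,t_1]\to(0,\infty)$ such that
\begin{equation}\label{e:kur}
|\nabla F|^2\ge\psi_1(|F|)\quad\text{on }\{0<|F|\le t_1\}.
\end{equation}

We first reduce the problem to finite dimension. Let $\chi_i\in C_c^\infty((0,1))$ be a sequence with dense span in $L^2((0,1),y^a)$. Let $V$ be spanned by $\chi_i(y)\cos k\phi$ and $\chi_i(y)\sin k\phi$ for $i,k\le k_0$, and let $P$ be the $L^2$-projection onto $V$. Set $M:=\Lambda+1$. Since $\Hs$ embeds compactly in $L^2$, we can fix $k_0$ so large that
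\begin{equation}\label{e:coer}
Q(v)+M\|Pv\|^2=\|v\|_\Hs^2-M\|v-Pv\|^2\ge\tfrac12\|v\|_\Hs^2\quad\text{for every }v\in\Hs.
\end{equation}
Fix $y_0>0$ such that all functions of $V$ vanish on $\{y\le4y_0\}$. For $\xi\in V$, let $v_\xi$ be the unique minimizer in $K$ of the strictly convex functional
$$J(v,\xi):=Q(v)+M\|Pv-\xi\|^2,$$
and set $G(\xi):=J(v_\xi,\xi)$ and $f_\xi:=M(\xi-Pv_\xi)\in V$. The pair $(v_\xi,f_\xi)$ satisfies \eqref{e:vi}. Testing with $\varphi=0$ and $\varphi=2v_\xi$ gives $Q(v_\xi)=\langle f_\xi,v_\xi\rangle$, and so
\begin{equation}\label{e:euler}
G(\xi)=\langle f_\xi,\xi\rangle.
\end{equation}
By \eqref{e:ext}, the homogeneous extension of $v_\xi$ solves the obstacle problem near $\Eq$. Hence $v_\xi$ is continuous, and
\begin{equation}\label{e:mu}
Q(v_\xi,\varphi)-\langle f_\xi,\varphi\rangle=\int_{\Eq}\mu\,\varphi\,d\phi\quad\text{for every }\varphi\in\Hs,
\end{equation}
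where $\mu$ is continuous and vanishes on $\{v_\xi>0\}$.

\begin{lemma}[Number of arcs]\label{l:arcs}
The number of connected components of $\{v_\xi>0\}\cap\Eq$ is bounded independently of $\xi\in V$.
\end{lemma}

\begin{proof}
Suppose that for every $n\ge2$ there is $v=v_{\xi_n}$ with $n$ distinct components $(\alpha_i,\beta_i)$. Let $h>0$ be smaller than all their lengths, and set $\tilde v(\phi,y):=v(\phi+h,y)$ and $w_n:=\tilde v-v$. Then
$$w_n(\alpha_i,0)>0>w_n(\beta_i-h,0)\quad\text{for }i=1,\dots,n.$$
Multiplying $\xi_n$ by a positive constant, we may assume $\|w_n\|_{L^2(\{y<3y_0\})}=1$.

We claim that $w_n$ is bounded in $H^1(\{y<3y_0\})$. The argument for \eqref{e:cacc} gives $Q(\eta w_n)\le\int|\nabla\eta|^2w_n^2$ for cutoffs $\eta$ supported in $\{y<3y_0\}$. This gives the bound on $\{y<2y_0\}$. Next write $w_n=w_n^{\rm lo}+w_n^{\rm hi}$, where $w_n^{\rm lo}$ collects the Fourier modes $|k|\le k_0$ in $\phi$. On $\{0<y<4y_0\}$ each mode solves a fixed homogeneous linear ODE. So $w_n^{\rm lo}$ lies in a fixed finite dimensional space there, and it is bounded in $C^1(\{y_0\le y\le3y_0\})$. Since $V$ contains no high modes, $w_n^{\rm hi}$ solves
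\begin{equation}\label{e:lin}
\dive(y^a\nabla w)+\Lambda y^aw=0
\end{equation}
in the whole open hemisphere. Let $\eta(y)$ vanish for $y\le y_0$ and equal $1$ for $y\ge2y_0$. Then $P(\eta w_n^{\rm hi})=0$, so by \eqref{e:coer}
$$\tfrac12\|\eta w_n^{\rm hi}\|_\Hs^2\le Q(\eta w_n^{\rm hi})=\int|\nabla\eta|^2(w_n^{\rm hi})^2\le C.$$
This proves the claim.

Along a subsequence, $w_n$ therefore converges in $L^2(\{y<3y_0\})$, and locally smoothly in $\{0<y<3y_0\}$, to a nonzero solution $w$ of \eqref{e:lin}. Choose $y_1\in(0,3y_0)$ with $w(\cdot,y_1)\not\equiv0$. This analytic function has finitely many zeros, each of finite order. By Rolle's theorem, $w_n(\cdot,y_1)$ has at most $n_0$ zeros for large $n$, with $n_0\ge1$ independent of $n$.

Let $A:=\{0\le y<y_1\}$, and let $\Omega$ be a component of $\{w_n>0\}\cap A$. Suppose that $w_n=0$ on $\overline\Omega\cap\{y=y_1\}$. Then $\varphi:=w_n\mathbf 1_\Omega$ belongs to $\Hs$, and $\tilde v-\varphi,\ v+\varphi\in K$. The two variational inequalities give $Q(\varphi)=Q(w_n,\varphi)\le0$. As $P\varphi=0$, this contradicts \eqref{e:coer}. So $\overline\Omega$ meets $\{y=y_1,\ w_n>0\}$. The same argument applies to $-w_n$. Each component of $\{y=y_1,\ w_n>0\}$ meets the closure of only one $\Omega$. Hence $\{w_n>0\}\cap A$ has at most $n_0$ components.

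For $n>n_0$, two distinct points $\alpha_i,\alpha_j$ of the equator are thus joined by a path in $\{w_n>0\}\cap A$. The points $\beta_i-h$ and $\beta_j-h$ are joined by a path in $\{w_n<0\}\cup\{y\ge y_1\}$. These are disjoint paths in a closed disc joining interlaced pairs of boundary points, which is impossible.
\end{proof}

We now treat the endpoints of the arcs as independent variables. For $m\ge1$, let
$$U_m:=\{\alpha\in\R^{2m}:|\alpha_1|<2\pi,\ \alpha_1<\dots<\alpha_{2m}<\alpha_1+2\pi\}.$$
For $\alpha\in U_m$ and $\xi\in V$, let $I_\alpha:=\bigcup_i[\alpha_{2i-1},\alpha_{2i}]\subset\Eq$ and
$$G_m(\alpha,\xi):=\min\{J(v,\xi):v\in\Hs,\ v=0\text{ on }I_\alpha\}.$$
The following lemma is proved in Section \ref{s:def}.

\begin{lemma}[Definability]\label{l:def}
Each function $G_m:U_m\times V\to\R$ is definable.
\end{lemma}

\begin{proof}[\bf Proof of Proposition \ref{p:loj}]
Fix $\alpha^*\in U_m$. For $\alpha$ near $\alpha^*$, consider the diffeomorphism
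$$\Phi_\alpha(\phi,y):=\Big(\phi+\sum_i(\alpha_i-\alpha_i^*)\,\eta_i(\phi,y),\ y\Big),$$
where the cutoffs $\eta_i$ have disjoint supports in $\{y<y_0\}$ and equal $1$ near $(\alpha_i^*,0)$. It maps $I_{\alpha^*}$ onto $I_\alpha$. The quadratic forms $(v,\xi)\mapsto J(v\circ\Phi_\alpha^{-1},\xi)$ depend analytically on $\alpha$ in operator norm, and they are coercive in $v$. Hence $G_m$ is analytic.

Let $\xi^*\in V$. By Lemma \ref{l:arcs}, the zero set of $v_{\xi^*}$ in $\Eq$ is, up to finitely many points, either empty, or $\Eq$, or $I_{\alpha^*}$ for some $\alpha^*\in U_m$ with $m$ bounded. Consider the last case. By \eqref{e:mu} and convexity, $v_{\xi^*}$ is the minimizer that defines $G_m(\alpha^*,\xi^*)$. Thus
$$G_m(\alpha,\xi)\le J(v_{\xi^*}\circ\Phi_\alpha^{-1},\xi),\quad\text{with equality at }(\alpha^*,\xi^*),$$
so the two sides have the same gradient there. Since $v_{\xi^*}\circ\Phi_\alpha^{-1}\in K$, the right side with $\xi=\xi^*$ is minimal at $\alpha=\alpha^*$. Therefore
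$$G_m(\alpha^*,\xi^*)=G(\xi^*),\qquad\nabla_\alpha G_m(\alpha^*,\xi^*)=0,\qquad\nabla_\xi G_m(\alpha^*,\xi^*)=2f_{\xi^*}.$$
In the other two cases the same holds, with $G_m$ replaced by the quadratic form in $\xi$ obtained by minimizing $J(\cdot,\xi)$ on $\Hs$, or on the functions vanishing on $\Eq$. By Lemma \ref{l:def}, we can apply \eqref{e:kur} to these finitely many functions, restricted to $\|\xi\|<2$. We get
$$4\|f_\xi\|^2\ge\psi_1(|G(\xi)|)\quad\text{if }\|\xi\|\le1\text{ and }0<|G(\xi)|\le t_1.$$
It follows that
\begin{equation}\label{e:lojG}
|G(\xi)|\le t+C\frac{t}{\psi_1(t)}\|f_\xi\|^2\quad\text{for }\|\xi\|\le1\text{ and }t\in(0,t_1].
\end{equation}
Indeed, if $t<|G(\xi)|\le t_1$ we use that $t/\psi_1(t)$ is nonincreasing. If $|G(\xi)|>t_1$, then \eqref{e:euler} gives $|G(\xi)|\le G(\xi)^2/t_1\le\|f_\xi\|^2/t_1$.

Finally, let $(v,f)$ satisfy \eqref{e:vi}. By homogeneity we may assume $\|v\|=1$. Set $\xi:=Pv$. Then $J(v,\xi)=Q(v)$, and \eqref{e:vi} says that $v$ minimizes the convex functional $J(\cdot,\xi)-2\langle f,\cdot\rangle$ on $K$. Adding the variational inequalities of $v$ and $v_\xi$ and using \eqref{e:coer}, we get $\|v-v_\xi\|_\Hs\le2\|f\|$. Hence
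$$\|f_\xi\|\le2M\|f\|,\qquad0\le Q(v)-G(\xi)\le2\langle f,v-v_\xi\rangle\le4\|f\|^2.$$
Together with \eqref{e:lojG}, this gives \eqref{e:loj} with $\psi_0=\psi_1/C$.
\end{proof}

\section{Proof of Lemma \ref{l:def}}\label{s:def}

The function $G_m$ is analytic, so the difficulty is at $\de U_m$, where endpoints collide. We cut out a half-disc around each cluster of endpoints and argue by induction on the size of the cluster. The energy of a half-disc depends on infinitely many boundary data, so we need a substitute for definability in Hilbert spaces.

Let $X\subset\R^n$ be definable and let $\cX$ be a Hilbert space. A family of functions $q_x:\cX\to\R$, $x\in X$, is \emph{tame} if $X$ is a finite union of definable sets on each of which
\begin{equation}\label{e:tame}
q_x(v)=\inf_{p\in\R^j}\Psi_{\omega(x)}(v,p).
\end{equation}
Here $j\ge0$, the map $\omega$ is definable with values in a compact subset of an open set $O\subset\R^l$, and $\Psi$ is a real analytic map from $O$ to the Banach space of bounded quadratic forms on $\cX\times\R^j$.

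Tameness is preserved by sums, by multiplication by positive constants, by composition with a fixed bounded linear map, and by definable changes of the parameter. A bounded definable family of quadratic forms on a finite dimensional space is tame: take its coefficients as $\omega$.

\begin{lemma}\label{l:tame}
{\rm(a)} Let $q_x$ be tame on $\cX\times\cY$, and suppose that $\tilde q_x(v):=\inf_{w\in\cY}q_x(v,w)$ is always finite. Suppose that there are $c>0$ and a closed subspace $\cY_0\subset\cY$ of finite codimension such that $q_x(0,w)\ge c\|w\|_\cY^2$ for all $x\in X$ and $w\in\cY_0$. Then $\tilde q_x$ is tame.

{\rm(b)} If $q_x$ is tame on a finite dimensional space, then $(x,v)\mapsto q_x(v)$ is definable.
\end{lemma}

\begin{proof}
(a) Work on a piece where \eqref{e:tame} holds. For $w\in\cY_0$ we have $\Psi_{\omega(x)}(0,w,0)\ge c\|w\|_\cY^2$. By continuity, the restriction of $\Psi$ to $\cY_0$ is coercive on an open neighborhood of the closure of the range of $\omega$. There the minimum of $\Psi$ over $\cY_0$ is a Schur complement, which is analytic because inversion of operators is analytic. We append the finitely many remaining coordinates of $w$ to $p$.

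(b) The coefficients of $\Psi$ are definable on a finite union of compact cubes that contains the range of $\omega$, and infima preserve definability.
\end{proof}

Let $D:=\{z\in\C:|z|<1,\ \im z>0\}$. Sobolev spaces on subsets of the upper half-plane carry the weight $(\im z)^a$. The map
$$\Pi(z):=\frac{(1-|z|^2,\ 2\operatorname{Re}z,\ 2\im z)}{1+|z|^2}$$
sends the upper half-plane conformally onto $\Sp$. In the chart $z\mapsto\Pi(rz)$, the contribution of a region $\Omega$ to $Q$ is $r^aq_r(\cdot\,;\Omega)$, where
$$q_r(v;\Omega):=\int_\Omega\Big(\frac{2\im z}{1+r^2|z|^2}\Big)^a\Big(|\nabla v|^2-\frac{4\Lambda r^2v^2}{(1+r^2|z|^2)^2}\Big)\,d\mathcal L^2.$$
This form is analytic in $r\in\R$. By the Poincar\'e inequality, if $r_0$ is small then
\begin{equation}\label{e:coerD}
q_r(v;D)\ge c\|v\|_{H^1(D)}^2\quad\text{for $0<r\le r_0$ and $v=0$ on $\{|z|=1\}$.}
\end{equation}

Consider a half-annulus centered at $0$, and mark each of its two boundary segments as \emph{Dirichlet} or \emph{free}. Functions are required to vanish on the Dirichlet segments. Separation of variables leads to the problem $-(\sin^a\!\vartheta\;e')'=\mu\sin^a\!\vartheta\;e$ on $(0,\pi)$. Its normalized eigenfunctions and its eigenvalues are
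$$e_k=(1-\cos\vartheta)^{is}(1+\cos\vartheta)^{js}P_k(\cos\vartheta),\qquad\mu_k=\nu_k(\nu_k+a),\qquad\nu_k=k+(i+j)s,$$
for $k\ge0$. Here $P_k$ is a Jacobi polynomial of degree $k$, and each of $i,j$ is $1$ at a Dirichlet end and $0$ at a free end. Expanding in this basis, we see that the traces of $H^1$ functions on either semicircle form the Hilbert space
$$\cT:=\Big\{g=\sum g_ke_k:\ \|g\|_\cT^2:=\sum(1+k)g_k^2<\infty\Big\},$$
with bounded trace and extension operators. The space $\cT$ depends on the two marks. For $g,h\in\cT$, let $\mathcal E_{r,\ell}(g,h)$ be the minimum of $q_r(v;D\setminus\ell D)$ among functions that respect the marks and satisfy
$$v(e^{\mathrm i\vartheta})=g(\vartheta),\qquad v(\ell e^{\mathrm i\vartheta})=\ell^{-a/2}h(\vartheta).$$

\begin{lemma}[Neck lemma]\label{l:neck}
If $r_0,\ell_0\in(0,e^{-2})$ are small enough, the family $\mathcal E_{r,\ell}$, for $(r,\ell)\in(0,r_0]\times(0,\ell_0]$, is tame on $\cT\times\cT$.
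\end{lemma}

\begin{proof}
Put $z=e^{\tau+\mathrm i\vartheta}$ and $\zeta:=r^2e^{2\tau}$, and write
$$v=\Big(\frac{2e^\tau}{1+\zeta}\Big)^{-a/2}\sum_kp_k(\tau)e_k(\vartheta).$$
The energy splits into a sum over $k$. The term with $p=p_k$ is
\begin{equation}\label{e:mode}
\int_{\log\ell}^0\Big(p'^2+\big(\gamma_k^2-W(\zeta)\big)p^2\Big)d\tau-\Big[\frac a2\,\frac{1-\zeta}{1+\zeta}\,p^2\Big]_{\log\ell}^0,
\end{equation}
where
$$\gamma_k:=\nu_k+\frac a2,\qquad W(\zeta):=\frac{(4\Lambda+2a+a^2)\,\zeta}{(1+\zeta)^2}=\sum_{j\ge1}W_j\zeta^j.$$
The boundary values are
$$p(0)=\Big(\frac2{1+r^2}\Big)^{a/2}g_k,\qquad p(\log\ell)=\Big(\frac2{1+r^2\ell^2}\Big)^{a/2}h_k.$$
By \eqref{e:coerD}, there is a unique solution of
\begin{equation}\label{e:ode}
p''=\big(\gamma_k^2-W(\zeta)\big)p
\end{equation}
with these values. It minimizes \eqref{e:mode}, and for it the integral equals $[pp']_{\log\ell}^0$. Denote the minimum by $\mathcal E^k_{r,\ell}(g_k,h_k)$.
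\smallskip

\noindent\emph{The modes $k=0,1$.} In the variable $\zeta$, equation \eqref{e:ode} has a regular singular point at $0$. It has a basis of solutions made of powers of $\zeta$, $\log\zeta$ and functions analytic in $\{|\zeta|<1\}$. Hence $\mathcal E^k_{r,\ell}$ is definable. It is uniformly bounded above, as one sees by testing with functions supported within distance $1$ of the endpoints. It is uniformly bounded below for small $r_0$, because $p(\tau)^2\le2p(0)^2+2|\tau|\int p'^2$ implies $\int|W|p^2\le Cr^2\big(p(0)^2+\int p'^2\big)$. So it is tame.
\smallskip

\noindent\emph{The modes $k\ge2$.} Here $\gamma:=\gamma_k=\gamma_2+k-2>1$, and we need estimates uniform in $k$. We look for solutions
$$p_+=e^{\gamma\tau}F_+(\zeta),\qquad p_-=\ell^\gamma e^{-\gamma\tau}\big(F_-(\zeta)+b\,\tau\zeta^\gamma F_+(\zeta)\big),\qquad F_\pm=\sum_{n\ge0}c_n^\pm\zeta^n,$$
with $c_0^\pm=1$, and with $b=0$ unless $\gamma$ is an integer. Equation \eqref{e:ode} becomes
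\begin{align*}
4n(n+\gamma)c_n^+&=-\sum_{j=1}^nW_jc_{n-j}^+,\\
4n(n-\gamma)c_n^-&=-\sum_{j=1}^nW_jc_{n-j}^--2b(2n-\gamma)c_{n-\gamma}^+.
\end{align*}
The last term is present only if $\gamma$ is an integer and $n\ge\gamma$. In that case the equation for $n=\gamma$ determines $b$, and we set $c_\gamma^-=0$.

Let $\delta_0:=\min\{|n-\gamma_2|:n\in\Z,\ n\ne\gamma_2\}\in(0,1]$, and choose $R>1$ with $\sum_j|W_j|R^{-j}\le\delta_0$. Neither depends on $k$. Induction on $n$ gives
$$|c_n^\pm|\le R^n,\qquad|b|\le R^\gamma/2.$$
Indeed, each sum on the right is at most $\delta_0R^n$ in absolute value, and for integers $n>\gamma$ we have $2(2n-\gamma)\le4n(n-\gamma)$.

Set $\omega:=(r,\ell,\ell^{\gamma_2},\ell\log\ell)$. Then $\ell^\gamma=\omega_3\omega_2^{k-2}$. If $\gamma$ is an integer, the value of $\tau\zeta^\gamma$ at $\tau=\log\ell$ is $\omega_1^{2\gamma}\omega_2^{2\gamma-1}\omega_4$. So the values of $p_\pm$ and $p_\pm'/\gamma$ at the two endpoints are holomorphic functions of $\omega$ on a polydisc about $0\in\C^4$ independent of $k$, with bounds independent of $k$. If the polydisc is small, the matrix
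$$\begin{pmatrix}p_+(0)&p_-(0)\\ p_+(\log\ell)&p_-(\log\ell)\end{pmatrix}$$
is within $\frac12$ of the identity for all $k\ge2$. Inverting it, we find that the coefficients of $\mathcal E^k_{r,\ell}/(1+k)$ are holomorphic in $\omega$ and bounded uniformly in $k$. By the Cauchy estimates, $\sum_{k\ge2}\mathcal E^k$ is an analytic function of $\omega$ with values in the bounded quadratic forms on $\cT\times\cT$. For small $r_0$ and $\ell_0$, the definable map $\omega$ stays in a compact subset of the polydisc.
\end{proof}

Fix $r_0$ and $\ell_0$ that work for all four choices of marks. For $m\ge1$, let
$$X_m:=\big\{(r,t):0<r\le r_0,\ -\tfrac12\le t_1<\dots<t_m\le\tfrac12\big\},\qquad X_m^0:=X_m\cap\{t_1=0\}.$$
A \emph{pattern} marks as Dirichlet or free each of the $m+1$ intervals into which $t$ divides $(-1,1)$. Given a pattern, let $\cN_{r,t}(g)$ be the minimum of $q_r(v;D)$ among functions that vanish on the Dirichlet intervals and equal $g$ on $\{|z|=1\}$. Here $g$ belongs to the space $\cT$ determined by the first and last marks.

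\begin{lemma}[Cluster lemma]\label{l:cluster}
For every $m$ and every pattern, the family $\cN_{r,t}$, $(r,t)\in X_m$, is tame.
\end{lemma}

\begin{proof}
Let $(\mathrm T_n)$ be the statement that $\cN$ is tame on $X_j^0$ for all $j\le n$ and all patterns.
\smallskip

\noindent\emph{Step 1: separating the clusters.} Assume $(\mathrm T_n)$. Let $(r^*,t^*)\in\overline{X_m}$, and suppose that no value is taken by more than $n$ coordinates of $t^*$. We show that $\cN$ is tame on the part of $X_m$ in a small cube around $(r^*,t^*)$.

For $t$ near $t^*$, group the $t_j$ into clusters according to the value of $t_j^*$. Let $c_i$ be the first point of the $i$-th cluster, and set
$$\Theta_i(z):=\frac{c_i+\eps z}{1-r^2c_i\eps z}.$$
Let $\Theta_i^*$ be this map at $(r^*,t^*)$. Fix $\eps\in(0,1)$ so small that the half-discs $\Theta_i^*(\overline D)$ are disjoint and lie in $\{|z|<\frac34\}$. The map $z\mapsto(rc_i+z)/(1-rc_iz)$ corresponds under $\Pi$ to a rotation about the vertical axis. Therefore
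$$q_r(v;\Theta_i(D))=\eps^aq_{\eps r}(v\circ\Theta_i;D).$$
Let $t^{(i)}$ be the image of the $i$-th cluster under $\Theta_i^{-1}$. Near $(r^*,t^*)$, the point $(\eps r,t^{(i)})$ depends definably on $(r,t)$ and belongs to $X_j^0$ for some $j\le n$.

Let $\Omega:=D\setminus\bigcup_i\Theta_i^*(\overline D)$, and set
$$\Phi(z):=z+\sum_i\eta_i(z)\big(\Theta_i\circ(\Theta_i^*)^{-1}(z)-z\big),$$
where the real cutoffs $\eta_i$ have disjoint supports in $\{|z|<\frac34\}$ and equal $1$ near $\Theta_i^*(\overline D)$. Near $(r^*,t^*)$, the map $\Phi$ is a diffeomorphism of $\Omega$ onto $D\setminus\bigcup_i\Theta_i(\overline D)$ that matches the real boundary segments. Moreover,
$$\frac{\im\Phi(z)}{\im z}=1+\sum_i\eta_i(z)\Big(\big|(\Theta_i\circ(\Theta_i^*)^{-1})'(z)\big|-1\Big)$$
is close to $1$ and analytic in $(r,c)$, uniformly in $z$. So $v\mapsto q_r(v\circ\Phi^{-1};\Phi(\Omega))$ is an analytic family of bounded forms on $H^1(\Omega)$.

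Let $\cY$ be the space of functions in $H^1(\Omega)$ that vanish on $\{|z|=1\}$ and on the Dirichlet segments of $\de\Omega$. Let $g\mapsto\hat g$ be a fixed bounded linear extension that respects the marks and is supported in $\{|z|>\frac34\}$. Minimizing first inside the half-discs, we get
$$\cN_{r,t}(g)=\inf_{v\in\cY}\Big\{q_r\big((\hat g+v)\circ\Phi^{-1};\Phi(\Omega)\big)+\eps^a\sum_i\cN_{\eps r,t^{(i)}}\big(v\circ\Theta_i^*|_{\{|z|=1\}}\big)\Big\}.$$
The expression in braces is tame by $(\mathrm T_n)$. For $g=0$ it is the energy of an extension of $v\circ\Phi^{-1}$ to $D$, so it is at least $c\|v\|^2_{H^1(\Omega)}$ by \eqref{e:coerD}. Lemma \ref{l:tame}(a) applies.
\smallskip

\noindent\emph{Step 2: induction.} On $X_1^0$ the function space is fixed and $q_r$ is analytic in $r$. So $(\mathrm T_1)$ follows from \eqref{e:coerD} and Lemma \ref{l:tame}(a).

Assume $(\mathrm T_{n-1})$. By Step 1 and compactness, $\cN$ is tame on $X_n\cap\{t_n-t_1\ge\ell_0/2\}$. At the remaining points of $X_n^0$, set $\ell:=2t_n<\ell_0$. Since $q_r(v;\ell D)=q_{\ell r}(\ell^{a/2}v(\ell\,\cdot);D)$, we have
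$$\cN_{r,t}(g)=\inf_{h\in\cT}\big\{\mathcal E_{r,\ell}(g,h)+\cN_{\ell r,\,t/\ell}(h)\big\}.$$
The configuration $t/\ell$ has diameter $\frac12$, so the second term is tame. The first is tame by Lemma \ref{l:neck}. For $g=0$, the expression in braces equals $q_r(v;D)$ for a function $v$ that vanishes on $\{|z|=1\}$ and equals $\ell^{-a/2}h$ on $\{|z|=\ell\}$. By \eqref{e:coerD}, scaling and separation of variables, it is at least
$$c\int_{D\cap\{\ell<|z|<2\ell\}}(\im z)^a|\nabla v|^2\,d\mathcal L^2\ge c'\sum_{k\ge1}(1+k)h_k^2,$$
where we used $\mu_k\ge ck^2$. Lemma \ref{l:tame}(a), with $\cY_0=\{h_0=0\}$, gives $(\mathrm T_n)$.

Finally, $(\mathrm T_m)$ lets us apply Step 1 at every point of the compact set $\overline{X_m}$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{l:def}]
By compactness it suffices to consider $\alpha\in U_m$ in a small cube around a point $\alpha^*\in\overline{U_m}$. Let $\phi_i$ be the distinct points of $\Eq$ among the $\alpha_j^*$. Let $\Pi_i$ be the map $z\mapsto\Pi(rz)$ followed by the rotation by $\phi_i$. Fix $r\le r_0$ so small that the sets $\Pi_i(\overline D)$ are disjoint and lie in $\{y<y_0\}$, and let $\Omega$ be their complement in $\Sp$.

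In the chart $\Pi_i$, the endpoints near $\phi_i$ have coordinates $r^{-1}\tan\frac{\alpha_j-\phi_i}2\in[-\frac12,\frac12]$. They form a configuration $t^{(i)}$ with a fixed pattern, which depends definably on $\alpha$. The projection $Pv$ depends only on $v|_\Omega$. Hence
$$G_m(\alpha,\xi)=\inf_v\Big\{\int_\Omega\big(|\nabla v|^2-\Lambda v^2\big)+M\|Pv-\xi\|^2+r^a\sum_i\cN_{r,t^{(i)}}\big(v\circ\Pi_i|_{\{|z|=1\}}\big)\Big\},$$
where $v$ ranges over the fixed space of functions in $H^1(\Omega)$ that vanish on the Dirichlet arcs of $\de\Omega$. The expression in braces is tame by Lemma \ref{l:cluster}. For $\xi=0$ it is at least $\frac12\|v\|_{H^1(\Omega)}^2$ by \eqref{e:coer}. Both parts of Lemma \ref{l:tame} now give the result.
\end{proof}

\begin{oss}[A rate for $s\ne\frac12$]
If $s\ne\frac12$, no $\gamma_k$ is an integer and no logarithms occur in Lemma \ref{l:neck}. Then $G_m$ is definable in the o-minimal structure generated by restricted analytic functions and real powers. There, every positive definable function of one variable is asymptotic at $0$ to a multiple of a power \cite{mil}. So we may take $\psi(t)=ct^p$ with $p=p(s,\lambda)\in(1,2)$, which gives $w_j\le Cj^{-1/(p-1)}$. Summing \eqref{e:length}, we see that $\Sigma$ can be chosen so that, for $x_0\in\mathcal S_\lambda\setminus\Sigma$ and small $r$,
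$$\|u_{x_0,r}-u_{x_0}\|_{L^2(\de B_1,|x_d|^a)}\le C_{x_0}|\log r|^{-\frac{2-p}{2(p-1)}}.$$
\end{oss}

\appendix

\section{About Remark \ref{r:sharp}}\label{a}

We show that, for every $s\in(0,1)$ and every large odd $k$, the set $\mathcal F_s$ meets the interval $(k+s,\lambda_*)$, where $\lambda_*:=k+\min\{1,2s\}$. This interval contains no two-dimensional frequency. For $s=\frac12$, solutions with such frequencies were first constructed in \cite{frsa}.

Let $k\ge3$ be odd and $\lambda\in[k+s,\lambda_*)$. For $j\in\{0,k,2k,\dots\}$, set $A:=\frac{j-\lambda}2$ and $B:=\frac{j+\lambda}2+1-s$. Equation \eqref{e:lin} has the solutions $E_j(y)e^{\pm\mathrm ij\phi}$, where $E_j$ is the multiple of
$$(1-y^2)^{j/2}\,{}_2F_1(A,B;j+1;1-y^2)$$
with $E_j(0)=1$. By Gauss's connection formula this normalization is possible, and
$$\sigma_j:=-\lim_{y\to0}y^aE_j'(y)=c_s\frac{\Gamma(A+s)\Gamma(B+s)}{\Gamma(A)\Gamma(B)},\qquad c_s:=\frac{2\Gamma(1-s)}{\Gamma(s)}.$$
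In our range of $\lambda$ we have $\sigma_k<0$, all other $\sigma_j$ are positive, and $\sigma_j/j^{2s}\to4^{-s}c_s$ uniformly in $\lambda$. On the modes $|j|\ge2k$ the form $Q$ is coercive, since $\Lambda<4k^2$. So every $\frac{2\pi}k$-periodic function $g=\sum g_je^{\mathrm ij\phi}\in H^s(\Eq)$ has the extension $v_g:=\sum g_jE_{|j|}e^{\mathrm ij\phi}\in\Hs$, and
\begin{equation}\label{e:dtn}
Q(v_g,\varphi)=2\pi\sum_{j\in k\Z}\sigma_{|j|}\,g_j\overline{\varphi_j}\quad\text{for every }\varphi\in\Hs,
\end{equation}
where the $\varphi_j$ are the Fourier coefficients of the trace of $\varphi$. Define
$$\mathfrak m(\lambda):=\min\Big\{\sum_{j\in k\Z}\sigma_{|j|}|g_j|^2:\ g\ge0\text{ is $\tfrac{2\pi}k$-periodic},\ g_0=1\Big\}.$$
Since $|g_j|\le1$, the sublevel sets are bounded in $H^s$, locally uniformly in $\lambda$. Hence the minimum is attained and $\mathfrak m$ is continuous.

At $\lambda=k+s$, the reflection formula gives
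$$\frac{\sigma_0}{c_s}=\bigg(\frac{\Gamma(1+\frac{k+s}2)}{\Gamma(1+\frac{k-s}2)}\bigg)^2\sim\Big(\frac k2\Big)^{2s},\qquad\frac{\sigma_k}{c_s}=\frac{\Gamma(\frac s2)\,\Gamma(k+1+\frac s2)}{\Gamma(-\frac s2)\,\Gamma(k+1-\frac s2)}=O(k^s).$$
So $\mathfrak m(k+s)\ge\sigma_0+2\sigma_k>0$ for large $k$. On the other hand, $g=1+\cos k\phi$ gives $\mathfrak m\le\sigma_0+\sigma_k/2$, which is negative near $\lambda_*$. Indeed, if $s\le\frac12$ then $\sigma_0$ stays bounded and $\sigma_k\to-\infty$. If $s>\frac12$ then $\sigma_0\to0$ and $\sigma_k$ has a negative limit.

Thus $\mathfrak m(\lambda)=0$ for some $\lambda\in(k+s,\lambda_*)$. The corresponding $g$ minimizes the quadratic form on the whole cone of nonnegative periodic functions. The right side of \eqref{e:dtn} does not change if $\varphi$ is averaged over the rotations by multiples of $\frac{2\pi}k$. Hence $Q(v_g,\varphi)\ge0$ for all $\varphi\in K$, and $Q(v_g)=0$. This is \eqref{e:vi} with $f=0$, so the homogeneous extension of $v_g$ is a solution in $\R^3$. Since $g\not\equiv0$, the origin is a free boundary point. Adding dummy variables gives a $(d-3)$-plane of free boundary points of frequency $\lambda$ in $\R^d$.

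\end{document}
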